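\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\oo}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ddiv}{div}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Jumps of log discrepancies and termination of flips]{On jumps of log discrepancies and termination of flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $n$-dimensional flip moves the log discrepancy of some valuation across any prescribed fractional level, at height at most $n+1$. The bound does not depend on the Cartier indices of the two sides. We deduce an explicit lower bound for the effect of a flip, and that in any dimension a sequence of flips terminates unless the Betti numbers of its log resolutions tend to infinity. We do not prove the termination conjecture in general.
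\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The termination conjecture predicts that a klt pair admits no infinite sequence of flips. Most approaches start from the fact that a flip increases log discrepancies. The difficulty is that the Cartier index may grow along the sequence, so the increase might become arbitrarily small.

Shokurov~\cite{Sho04} proposed to overcome this with the ascending chain condition and lower semicontinuity for minimal log discrepancies. The second is the subject of the recent preprint~\cite{Lan26}, and the first is open. Birkar~\cite{Bir07} used log canonical thresholds instead. Building on this, Hacon and Moraga~\cite{HM18} reduced termination for generalized pairs with a weak Zariski decomposition to termination in lower dimension. Termination has since been obtained for fourfolds~\cite{OAIa} and for pairs with big boundary~\cite{Has26,HH26}, and minimal models exist in all dimensions~\cite{OAIb}. Arbitrary sequences of flips in high dimension remain open.

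In this article we show that the increase can never be small for all valuations of bounded log discrepancy at once. We work over $\mathbb C$. An \emph{integral valuation} is a valuation $v=k\ord_E$, where $E$ is a prime divisor over the variety and $k\in\zz_{\ge0}$. Its log discrepancy is $a_v=ka_E$.

\begin{introthm}\label{crossing}
Let $X$ be a $\qq$-factorial klt variety of dimension $n$, and let $(X,B+M)$ be a generalized log canonical pair with nef part $M'$. Let $m$ be a positive integer such that $mB$ is integral and $mM'$ is Cartier. Let $X\dashrightarrow X^+$ be a flip for $K_X+B+M$. Then for every $\theta\in\rr$ there are an integral valuation $v$ and a number $t\in\theta+\frac1m\zz$ such that
\[
a_v(X,B+M)<t\le a_v(X^+,B^++M^+)\qquad\text{and}\qquad t\le n+1.
\]
\end{introthm}

This gives a lower bound for the effect of a flip that involves only the variety being flipped.

\begin{introcor}\label{gap}
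In Theorem~\ref{crossing}, let $r$ be a multiple of $m$ such that $r(K_X+B+M)$ is Cartier. Then there is an integral valuation $v$ with $a_v(X,B+M)<n+1$ and
\[
a_v(X^+,B^++M^+)\ge a_v(X,B+M)+1/r.
\]
\end{introcor}

Consider a log resolution $W$ of a projective generalized pair, on which the nef part descends, with snc divisor $\sum E_a$. Add up the Betti numbers of $W$ and of all intersections of the $E_a$. Let $b(X,B+M)$ be the minimum of this sum over all such $W$.

\begin{introthm}\label{termination}
Let $(X_i,B_i+M_i)$, $i\ge0$, be an infinite sequence of flips of projective $\qq$-factorial generalized klt pairs with $\qq$-coefficients, in any dimension. Then $b(X_i,B_i+M_i)\to\infty$.
\end{introthm}

No scaling, bigness or pseudo-effectivity is assumed, and the proof uses neither of Shokurov's conjectures. The theorem falls short of the termination conjecture, because we cannot bound $b$ along an arbitrary minimal model program.

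The closest earlier result is the local theorem used in the recent proof of termination with scaling; see~\cite[Theorem 4.1]{HW26}, where it is credited to OpenAI. For a sequence of klt germs with cyclic group actions, it gives valuations with prescribed characters and bounded log discrepancy. It requires passing to a subsequence and to a power of the group element, and the bound is not specified. Our local input, Proposition~\ref{local}, has the explicit bound $\dim V$.

The proof combines several known ideas. We encode the flip by a $\mathbb G_m$-variety as in~\cite{Tha96,Wlo00}. We use Frobenius as in Mori's bend and break, which Li and Zhou~\cite{LZ25} applied to bound minimal log discrepancies of isolated Fano cones. We count deformations of arcs following Denef--Loeser~\cite{DL99} and Drinfeld~\cite{Dri02}. The invariant behind Theorem~\ref{termination} is a rounded version of Batyrev's stringy $E$-function~\cite{Bat99}.

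\section{Preliminary results}

\subsection{Generalized pairs and Koll\'ar components}
We use generalized pairs as in~\cite{BZ16,HM18}. If $G$ is a $\qq$-Cartier divisor, then $v(G)$ is the value of $v$ on its pull-back. If $X$ is $\qq$-factorial, the negativity lemma gives $a_v(X,B+M)\le a_v(X,0)$. With $m$ as in Theorem~\ref{crossing}, the definition of log discrepancies gives
\begin{equation}\label{cong}
m\,a_v(X,B+M)\equiv-v\bigl(m(K_X+B+M)\bigr)\pmod\zz.
\end{equation}

A \emph{Koll\'ar component} over a closed point $x$ of a klt pair $(V,\Delta)$ is a prime divisor $E$ with the following property. There is a projective birational morphism $Y\to V$, an isomorphism away from $x$, whose fiber over $x$ is $E$, such that $-E$ is ample over $V$ and $(Y,\Delta_Y+E)$ is plt. Koll\'ar components exist by~\cite[Lemma 1]{Xu14}.

\subsection{Jets}
In this subsection and the next, $\kk$ is an algebraically closed field of any characteristic.

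\begin{lemma}\label{jets}
Let $W$ be smooth of dimension $d$, let $\sum E_a$ be an snc divisor, and let $\psi\colon W\to\mathbb A^d$ be generically \'etale with Jacobian divisor $J$. Let $\gamma\colon\Spec K[[t]]\to W$ be an arc with finite orders $\nu_a=\ord_\gamma E_a$ and $e=\ord_\gamma J$. If $N>2e+\sum\nu_a$, then the coefficients of $\psi\gamma$ modulo $t^N$ generate a field of transcendence degree at most $dN-\sum\nu_a-e$ over $\kk$.
\end{lemma}

\begin{proof}
The jets modulo $t^N$ with these orders form a locally closed set $T$ of dimension at most $dN-\sum\nu_a$. The jets congruent to a given point of $T$ modulo $t^{N-e}$ form an affine space contained in $T$. Since $2(N-e)\ge N$, the map induced by $\psi$ on this space is affine linear. Its linear part is the Jacobian matrix modulo $t^e$, whose kernel has dimension $e$. Hence the image of $T$ has dimension at most $\dim T-e$.
\end{proof}

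\subsection{Deformations of cones}\label{cones}
Let $C$ be a smooth projective curve of genus $g_C$, and let $L$ be a line bundle of degree $k\ge2g_C+1$. Put $S=\Spec\bigoplus_{j\ge0}H^0(L^j)$, and let $R$ be its complete local ring at the vertex. Choose $\epsilon,t\in H^0(L)$ without common zeros, such that $\epsilon$ has simple zeros.

The ring $R$ is free of rank $k$ over $\kk[[\epsilon,t]]$, and $\epsilon\colon S\to\mathbb A^1$ is smooth away from the vertex. The ring $R/\epsilon$ is reduced, with normalization $\kk[[t]]^k$. The cokernel of the normalization has dimension $k-1$ in degree zero and $g_C$ in degree one, and it vanishes in higher degrees. So its length is
\[
\delta=k-1+g_C.
\]

For a complete Noetherian local $\kk[[\epsilon]]$-algebra $\Lambda$, put
\[
R_\Lambda=R\otimes_{\kk[[\epsilon,t]]}\Lambda[[t]].
\]
This is the completion of $S_\Lambda=S\times_{\mathbb A^1}\Spec\Lambda$ at the vertex. Suppose that $\Lambda$ is a normal domain in which $\epsilon\ne0$. Then $S_\Lambda$ is flat over $\Lambda$ with Cohen--Macaulay fibers, and smooth over $\Lambda$ outside a set of codimension two. Hence $S_\Lambda$ is normal, and so is $R_\Lambda$ by excellence.

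We fix the following data:
\begin{enumerate}
\item a normal affine $\qq$-Gorenstein variety $V$ of dimension $d$;
\item a resolution $\mu\colon W\to V$, which is an isomorphism over $V_{\rm sm}$ and whose exceptional locus is an snc divisor $\sum E_a$;
\item a finite birational morphism $V\to\{F(x,y)=0\}\subset\mathbb A^d\times\mathbb A^1$, with $F$ monic in $y$ and $h=\partial F/\partial y$ nonzero on $V$;
\item an effective Weil divisor $G$ and a function $g$ with $\ddiv g=rG$.
\end{enumerate}
The projection $\pi\colon V\to\mathbb A^d$ is \'etale where $h\neq0$. Its ramification divisor $Q$ is effective, $\qq$-Cartier and supported on $\{h=0\}$.

\begin{definition}
A \emph{cone in $V$} consists of the following. First, a local $\kk[[\epsilon]]$-algebra $\Lambda=K[[\varpi]]$, where $K\supset\kk$ is algebraically closed and $\epsilon\neq0$ in $\Lambda$. Second, a $\kk$-morphism $f\colon\Spec R_\Lambda\to V$ that sends $\{\epsilon\ne0\}$ into $V_{\rm sm}$.

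The closed fiber gives $k$ arcs $\gamma_j\colon\Spec K[[t]]\to V$, called the \emph{branches}. We require that $hg$ does not vanish identically on any branch. The branches lift to $W$, and we put
\[
a(\gamma_j)=\sum_a\ord_{\gamma_j}(E_a)\,a_{E_a}(V).
\]
\end{definition}

\begin{proposition}\label{count}
Given a cone in $V$, there is a cone in $V$ with the same classes $\ord_{\gamma_j}g\in\zz/r$ whose branches satisfy $\sum_ja(\gamma_j)\le d\delta$.
\end{proposition}

\begin{proof}
Among the cones with the given classes, choose $(\Lambda,f)$ minimizing $\sum_j\ord_{\gamma_j}h$. Write $x_0,y_0,h_0$ for the pull-backs of $x,y,h$. Put $\Omega=\operatorname{Frac}\Lambda$, $A=R_\Lambda[1/\varpi]$ and $\rho=\sum_j\ord_{\gamma_j}Q$.

The quotient of $R_\Lambda$ by a local equation of a multiple of $Q$ is finite and free over $\Lambda$. So $\rho$ is the degree of $f^*Q$ on $\Spec A$. Equivalently, $d\pi$ embeds $H^0(\Spec A,f^*T_V)$ in $A^d$ with codimension $\rho$ over $\Omega$.

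The divisors $E_a$ and the Jacobian divisor $J=K_{W/V}+\mu^*Q$ of $\pi\mu$ are supported on $\{h=0\}$. We may therefore fix $N$ such that Lemma~\ref{jets} applies to every arc $\gamma$ with $\ord_\gamma h\le\max_j\ord_{\gamma_j}h$.

\emph{Step 1. A finite dimensional deformation of $f$.}
Let $e_1,\dots,e_k$ be a basis of $R$ over $\kk[[\epsilon,t]]$. Let $\xi$ be a $d$-tuple of linear combinations of the $t^ie_l$, $i<N$, with $dkN$ indeterminate coefficients. Choose a free $\Lambda$-submodule $\mathcal M\subset R_\Lambda$ that maps isomorphically onto $R_\Lambda/(th_0)$, and let $\eta$ be an indeterminate element of $\mathcal M$. Over $P=\Lambda[[\xi,\eta]]$ put
\[
x=x_0+\xi,\qquad y_1=y_0+\eta,\qquad h_1=F_y(x,y_1).
\]
The element $th_1^2$ is a nonzerodivisor on the closed fiber, so $R_P/(th_1^2)$ is finite and free over $P$. Let $I\subset P$ be generated by the coordinates of $F(x,y_1)$ in this module, and put $D=P/I$.

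In $R_D$ we can write $F(x,y_1)=th_1^2c$. Then
\[
F(x,y_1+th_1z)=th_1^2\bigl(c+z+tz^2\Phi(z)\bigr)
\]
for a polynomial $\Phi$. By Hensel's lemma the bracket has a root $z$. We obtain a root $y=y_1+th_1z$ of $F(x,\cdot)$ in $R_D$, which equals $y_0$ modulo $\mathfrak p=(\xi,\eta)$.

We claim that $D$ is finite over $\Lambda[[\xi]]$. Modulo $(\varpi,\xi)$, both $y$ and $y_0$ are roots of $F(x_0,\cdot)$. So $y-y_0$ is killed by an element that restricts to $h_0$ on the closed fiber. Such an element is a nonzerodivisor, hence $y=y_0$. It follows that $(h_1)=(h_0)$ and $\eta\in(th_0)$, so $\eta=0$. Thus $D/(\varpi,\xi)=K$, which proves the claim.

\emph{Step 2. We have $\dim D_{\mathfrak p}\ge dkN-\rho$.}
Choose an $\Omega$-linear complement $\mathcal C$ to $H^0(\Spec A,f^*T_V)$ in $A^d$. Recall that $\Spec A$ is affine and maps to $V_{\rm sm}$. We can therefore construct, order by order in $\xi$, a formal deformation $\hat f$ of $f|_{\Spec A}$ and a series $o(\xi)\in\mathcal C[[\xi]]$ with
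\[
o(0)=0,\qquad \pi\hat f=x_0+\xi+o(\xi).
\]
Let $T$ be the quotient of $\Omega[[\xi]]$ by the $\rho$ coordinates of $o$, and let $T_l=T/(\xi)^l$.

Let $\hat y,\hat h\in A\otimes_\Omega T_l$ be the pull-backs of $y,h$. The map $\mathcal M\otimes T_l\to(A\otimes T_l)/(t\hat h)$ is bijective. So there is a unique $\eta$ with $y_0+\eta\equiv\hat y\pmod{t\hat h}$, and its coordinates are nilpotent. For this $\eta$ we have $(h_1)=(\hat h)$ and $F(x,y_1)\in(t\hat h^2)$. Since $R_P\otimes_PT_l=A\otimes_\Omega T_l$, the resulting map $P\to T_l$ kills $I$.

These maps are compatible, and give a surjection from the completion of $D_{\mathfrak p}$ onto $T$. This proves the inequality.

\emph{Step 3. A new cone.}
As $D/\mathfrak p=\Lambda$, some irreducible component of $\Spec D$ through $\mathfrak p$ has dimension at least $1+dkN-\rho$. Let $O$ be its normalization. It is a complete local domain in which $\epsilon\ne0$. Since $R_O$ is normal, $(x,y)$ lifts to a morphism $f_O\colon\Spec R_O\to V$.

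The set $\Sigma=f_O^{-1}(\operatorname{Sing}V)$ lies in $\{h=0\}$, so it is finite over $\Spec O$. Its image misses the primes above $\mathfrak p$, where $f_O$ is a base change of $f$. Hence $\Sigma$ does not dominate $\Spec O$, and it has codimension at least two. In particular, the divisor of $g$ on $\Spec R_O$ is divisible by $r$.

Let $\mathfrak q\subset O$ be a prime of height one containing $\varpi$. Complete $O_{\mathfrak q}$ and extend its residue field to an algebraic closure. By base change we obtain a cone in $V$. Its branches $\gamma_j'$ are defined over $(O/\mathfrak q)[[t]]$ and specialize to the $\gamma_j$.

We check that the classes of the branches have not changed. On the $j$-th branch, Weierstrass preparation gives
\[
g=(\text{unit})\cdot t^ep(t),
\]
with $p$ distinguished and $p(0)\neq0$. Then $e=\ord_{\gamma'_j}g$ and $e+\deg p=\ord_{\gamma_j}g$. An irreducible factor of $p$ over $\operatorname{Frac}(O/\mathfrak q)$ defines a point of $\Spec R_O$ above $\mathfrak q$ at which $t\ne0$. The local ring there is regular, because $O_{\mathfrak q}$ is a discrete valuation ring and $S_O$ is smooth over $O$ away from the vertex. So $g$ is a unit times an $r$-th power there. Thus every factor of $p$ has multiplicity divisible by $r$, and $e\equiv\ord_{\gamma_j}g\pmod r$.

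The order of an effective $\qq$-Cartier divisor along $\gamma_j'$ is at most its order along $\gamma_j$. By the minimality of $f$, equality holds for $\ddiv h$. Applying the inequality to $Q$ and to $l\ddiv h-Q$ for $l\gg0$, we get
\[
\sum_j\ord_{\gamma'_j}Q=\rho.
\]

\emph{Step 4. Counting parameters.}
The ring $O/\mathfrak q$ is finite over $K[[\xi]]$ and has dimension at least $dkN-\rho$. So the coordinates of $\xi$ in $O/\mathfrak q$ generate a field of transcendence degree at least $dkN-\rho$ over $K$.

The linear map $R/(\epsilon,t^N)\to(\kk[t]/t^N)^k$ is between spaces of equal dimension. Its cokernel, and hence its kernel, has dimension at most $\delta$. Moreover, $\pi\gamma_j'-\pi\gamma_j$ is the restriction of $\xi$ to the $j$-th branch, and $\pi\gamma_j$ has coefficients in $K$. Therefore the coefficients of all the $\pi\gamma_j'$ modulo $t^N$ have transcendence degree at least $dkN-\rho-d\delta$.

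By Lemma~\ref{jets} and the equality $J=K_{W/V}+\mu^*Q$, this transcendence degree is at most
\[
\sum_j\bigl(dN-a(\gamma_j')-\ord_{\gamma_j'}Q\bigr)=dkN-\rho-\sum_ja(\gamma'_j).
\]
Hence $\sum_ja(\gamma_j')\le d\delta$.
\end{proof}

\subsection{The $\mathbb G_m$-variety of a flip}\label{master}
Let $X\to Z\leftarrow X^+$ be a flip as in Theorem~\ref{crossing}, with $Z$ affine. Both $X$ and $X^+$ are $\qq$-factorial and klt. Choose a Cartier divisor $L$ on $X$ such that $-L$ is very ample and its strict transform $L^+$ is Cartier and very ample. Put
\[
V=\Spec\bigoplus_{j\in\zz}H^0(X,jL)\,u^j.
\]
Both halves of this ring are finitely generated, so $V$ is a normal variety of dimension $n+1$.

The $\mathbb G_m$-torsor of $L$ over $X$ is an open subset of $V$ with the same regular functions. Its complement therefore has codimension at least two. So every divisor $G$ on $X$ has a pull-back $G_V$. We have $L_V=\ddiv u$. If $K_X=\ddiv\omega$, the form $\omega\wedge du/u$ shows that $K_V=(K_X)_V$.

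For every $\qq$-divisor $G$ there is $c\in\qq$ such that $G-cL$ is the pull-back of a $\qq$-Cartier divisor on $Z$. In particular $G_V$ is $\qq$-Cartier.

A \emph{Gauss extension} of a valuation $v$ of $\mathbb C(X)$ is a valuation $w$ of $\mathbb C(X)(u)$ with $w(\sum g_ju^j)=\min_j\,(v(g_j)+jw(u))$.

\begin{lemma}\label{interpolation}
Let $w$ be an integral valuation over $V$, and let $v$ be its restriction to $\mathbb C(X)$. Then $v$ is an integral valuation, and there is $s\in[0,1]$ such that for all $\qq$-divisors $G$ and $\Theta$ on $X$,
\begin{align*}
w(G_V)&=(1-s)\,v(G)+s\,v(G^+),\\
a_w(V,\Theta_V)&\ge(1-s)\,a_v(X,\Theta)+s\,a_v(X^+,\Theta^+).
\end{align*}
Equality holds in the second line if and only if $w$ is a Gauss extension of $v$. In particular, $V$ is klt.
\end{lemma}

\begin{proof}
The restriction of a divisorial valuation is divisorial or trivial. The valuation $w$ is nonnegative in degrees $\pm1$, and $L^+$ and $-L$ are globally generated. Hence $v(L^+)\le w(u)\le v(L)$. Write $w(u)=(1-s)v(L)+sv(L^+)$. The first formula now holds for $L$ and for pull-backs from $Z$, so it holds for all $G$.

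Write $v=k\ord_F$, with $F$ a smooth divisor on a smooth model $Y$. Computing with $\omega\wedge du/u$ on $Y\times\mathbb P^1$ gives
\[
a_w(V,\Theta_V)=a_w\bigl(Y\times\mathbb P^1,F+\{0\}+\{\infty\}\bigr)+k(1+\ord_F\omega)-w\bigl((K_X+\Theta)_V\bigr).
\]
The first term is nonnegative, and it vanishes exactly for Gauss extensions. The other two terms add up to the required convex combination.

Finally, if $v$ is trivial then $w(u)=0$, so $w$ can be a Gauss extension only if it is trivial. Hence $V$ is klt.
\end{proof}

\section{Jumps of log discrepancies and termination of flips}

\subsection{Valuations of bounded log discrepancy}

\begin{proposition}\label{local}
Let $V$ be a klt variety of dimension $d\ge3$. Let $E$ be a Koll\'ar component over a closed point of $V$, and let $G$ be a $\qq$-Cartier Weil divisor. Then there is an integral valuation $w$ over $V$ with
\[
a_w(V)\le d\qquad\text{and}\qquad w(G)\equiv\ord_E(G)\pmod\zz.
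\]
\end{proposition}

\begin{proof}
Shrinking $V$ and adding a principal divisor to $G$, we may choose the data (1)--(4) of \S\ref{cones}. Let $Y\to V$ extract $E$, and write $(K_Y+E)|_E=K_E+\Delta_E$.

\emph{Step 1. A curve in $E$.}
In codimension two, a plt pair is a cyclic quotient of a smooth pair. So there is an open set $Y^\circ\subset Y$, with $E\setminus Y^\circ$ of codimension at least two in $E$, which is the coarse space of a smooth Deligne--Mumford stack $\mathcal Y$ with two properties:
\begin{itemize}
\item the divisor $\mathcal E\subset\mathcal Y$ above $E$ is smooth, and it is the root stack defined by $\Delta_E$;
\item $\mathcal Y\setminus\mathcal E$ is an open subset of $V_{\rm sm}$.
\end{itemize}

Since $-(K_E+\Delta_E)$ is ample, there is a general $\Gamma\ge0$ such that $(E,\Delta_E+\Gamma)$ is klt and $K_E+\Delta_E+\Gamma\sim_\qq0$. By~\cite[Theorem 2.1]{CP15}, the orbifold cotangent sheaf of a projective log canonical pair with pseudo-effective log canonical class is generically semipositive on an adapted cover. In our case it has degree zero, so it is semistable. By the Mehta--Ramanathan theorem, its dual is nef on a general complete intersection curve $C$ in the cover.

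The ramification indices along $\Delta_E$ are divisible by the orders of the stabilizers, so we obtain a morphism $\phi\colon C\to\mathcal E$. The nef bundle just found is a subsheaf of full rank in $\phi^*T_{\mathcal E}$, so $\phi^*T_{\mathcal E}$ is nef. The bundle
\[
\mathcal T=\phi^*T_{\mathcal Y}(-\log\mathcal E)
\]
is an extension of $\phi^*T_{\mathcal E}$ by $\oo_C$, hence it is nef too. The line bundle $L_0=\phi^*\oo(-\mathcal E)$ is ample, so $\mathcal T\otimes L_0$ is ample. Since $C$ is general, its image is not contained in the strict transform of $\{hg=0\}$.

\emph{Step 2. A cone in positive characteristic.}
Spread out all the data and pass to a general geometric fiber in characteristic $p>0$, keeping the notation. This preserves ampleness, the coefficients of the divisors involved, and which intersections of the $E_a$ are nonempty.

Let $\mathrm{Fr}\colon C\to C$ be a high power of Frobenius, regarded as a $\kk$-morphism by twisting the source. Put $L=\mathrm{Fr}^*L_0$ and $k=\deg L$. The minimal slopes of the Frobenius pull-backs of an ample bundle tend to infinity. So we may assume that
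\[
H^1(C,\mathrm{Fr}^*\mathcal T\otimes L^j)=0\qquad\text{for all }j\ge1.
\]

Let $\hat S$ be the formal neighborhood of the zero section $C$ in the total space of $L^{-1}$. The morphism $\mathcal Y\to[\mathbb A^1/\mathbb G_m]$ defined by $\mathcal E$ is smooth, with relative tangent bundle $T_{\mathcal Y}(-\log\mathcal E)$. We lift the morphism $\hat S\to[\mathbb A^1/\mathbb G_m]$ defined by $C$ order by order, starting from $\phi\circ\mathrm{Fr}$. The obstructions lie in the groups above. We obtain $\hat S\to\mathcal Y$ under which $\mathcal E$ pulls back to $C$. Taking global functions gives $f\colon\Spec R\to V$.

The ideal of $\operatorname{Sing}V$ generates on $\hat S$ an ideal that contains a power of the ideal of $C$. Hence $f$ sends the punctured spectrum into $V_{\rm sm}$.

For general $\epsilon\in H^0(L)$, the branches meet $\mathcal E$ transversally, away from the strict transform of $\{hg=0\}$. Thus $f$ is a cone in $V$ with $\ord_{\gamma_j}g=\ord_Eg$ for all $j$.

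\emph{Step 3. Conclusion.}
By Proposition~\ref{count}, there is an arc $\gamma$ with
\[
\ord_\gamma G\equiv\ord_EG\pmod\zz,\qquad a(\gamma)\le d\,\frac{k-1+g_C}{k}.
\]
The genus is fixed and $k$ can be arbitrarily large. The denominator of $a(\gamma)$ divides the Cartier index of $K_V$. So we may assume that $a(\gamma)\le d$.

Put $\nu_a=\ord_\gamma E_a$. The divisors $E_a$ with $\nu_a>0$ meet, so they also meet in characteristic zero. There, let $w$ be the monomial valuation with weights $\nu_a$ along a component of their intersection. It is an integral valuation with $a_w(V)=a(\gamma)$. Write $\mu^*G=G_W+\sum c_aE_a$ with $G_W$ integral. Then
\[
w(G)\equiv\sum c_a\nu_a\equiv\ord_\gamma G\pmod\zz.\qedhere
\]
\end{proof}

\begin{remark}
The bound $d$ is optimal. Let $V=\mathbb A^d/\mu_r$ with weights $(1,\dots,1)$, and let $G$ be the image of a coordinate hyperplane. Let $E$ be the toric divisor with weights $\frac1r(r-1,\dots,r-1,2r-1)$. Then every $w$ with $w(G)\equiv\ord_EG$ has $a_w(V)\ge d(r-1)/r$.
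\end{remark}

\subsection{Proofs of the main results}

\begin{lemma}\label{kollar}
In the notation of \S\ref{master}, there is a prime divisor $F$ over $X$ with $\ord_FL^+<\ord_FL$ and the following property. Let $k>0$ and $j$ be coprime integers with
\[
k\ord_FL^+<j<k\ord_FL.
\]
Then the Gauss extension $w$ of $k\ord_F$ with $w(u)=j$ equals $\ord_E$ for a Koll\'ar component $E$ over a closed point of $V$.
\end{lemma}

\begin{proof}
For small $\lambda>0$, the generalized pair $(X,(1-\lambda)(B+M))$ is klt, and its log canonical class is anti-ample over $Z$. Hence $X$ is of Fano type over $Z$, and there is a klt pair $(Z,\Delta)$.

Let $z$ be a closed point in the image of the flipping locus, and let $F$ be a Koll\'ar component of $(Z,\Delta)$ over $z$. The negativity lemma gives $\ord_FL^+<\ord_FL$. Take a general $\qq$-divisor in the anti-log canonical class of the plt blow-up. Its push-forward is a $\qq$-Cartier divisor $\Gamma\ge0$ such that $(Z,\Delta+\Gamma)$ is log canonical, with $F$ as its only log canonical place.

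Let $\Theta$ be the strict transform of $\Delta+\Gamma$ on $X$. By Lemma~\ref{interpolation}, $(V,\Theta_V)$ is log canonical. Its log canonical places are the Gauss extensions of multiples of $\ord_F$ that have a center on $V$.

The valuation $w$ is positive on all homogeneous elements of nonzero degree and on the ideal of $z$. So its center is a closed point. It has value group $\zz$, so $w=\ord_E$ for a log canonical place $E$. Since $V$ is klt, \cite[Corollary 1.4.3]{BCHM} and passage to an ample model give $Y\to V$ extracting only $E$, with $-E$ ample over $V$. The pair $(Y,E+\Theta_Y)$ is log canonical.

It remains to show that $(Y,E)$ is plt. Any other log canonical place $w'$ of $(Y,E)$ is a log canonical place of $(V,\Theta_V)$. After rescaling, it is a Gauss extension of $k\ord_F$ with $w'(u)\ne j$. There are homogeneous regular functions of both positive and negative degree, so one of them satisfies $w'(\varphi)<w(\varphi)$. Hence $w'(E)<1$. The strict transform $\Gamma_Y$ of $\Gamma_V$ then satisfies
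\[
w'(\Gamma_Y)=k\ord_F(\Gamma)\,\bigl(1-w'(E)\bigr)>0.
\]
So $a_{w'}(Y,E)\ge w'(\Gamma_Y)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crossing}]
We may assume that the base $Z$ of the flip is affine. Put $G=m(K_X+B+M)$, and write $a_v$ and $a_v^+$ for the generalized log discrepancies before and after the flip. Choose a multiple $r$ of $m$ such that all $a_v$ and $a_v^+$ lie in $\frac1r\zz$. Let $\alpha\in\frac1r\zz$ satisfy $\alpha<\theta\le\alpha+\frac1r$.

Choose $L$ as in \S\ref{master}. Then $G\equiv_ZcL$ with $c>0$. Replacing $L$ by a multiple, we may assume that $2c<m/r$. For $w$ as in Lemma~\ref{kollar},
\[
w(G_V)=k\ord_F(G-cL)+cj.
\]
Let $k$ be a large prime. As $j$ runs through its allowed range, these numbers form an arbitrarily long arithmetic progression with step $c$. So two consecutive values of $j$ satisfy
\begin{equation}\label{window}
-\tfrac1m\,w(G_V)\in\bigl(\alpha,\alpha+\tfrac1r\bigr)+\tfrac1m\zz.
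\end{equation}
One of them is prime to $k$. By Lemma~\ref{kollar} and Proposition~\ref{local}, there is an integral valuation $w'$ that satisfies~\eqref{window} and has $a_{w'}(V)\le n+1$.

Let $v$ and $s$ be associated with $w'$ by Lemma~\ref{interpolation}, and put $t'=(1-s)a_v+sa_v^+$. Then
\[
t'\le(1-s)\,a_v(X,0)+s\,a_v(X^+,0)\le a_{w'}(V)\le n+1.
\]
The integer $ma_v+v(G)$ in~\eqref{cong} is computed on a common resolution, so it equals $ma_v^++v(G^+)$. Hence $mt'\equiv-w'(G_V)\pmod\zz$. It follows that $\beta<t'<\beta+\frac1r$ for some $\beta\in\alpha+\frac1m\zz$.

We have $a_v\le t'\le a_v^+$, and the numbers $a_v$, $a_v^+$, $\beta$ and $n+1$ lie in $\frac1r\zz$. Therefore
\[
a_v\le\beta\qquad\text{and}\qquad\beta+\tfrac1r\le\min\{a_v^+,\,n+1\}.
\]
The number $t=\theta+\beta-\alpha$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gap}]
Apply Theorem~\ref{crossing} with $\theta=0$. Both $a_v(X,B+M)$ and $t$ lie in $\frac1r\zz$, so they differ by at least $1/r$.
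\end{proof}

\begin{proof}[Proof of Theorem~\ref{termination}]
Choose $m$ as in Theorem~\ref{crossing} for the first pair. It then works for all pairs in the sequence. Put $\varphi(a)=\lfloor ma\rfloor/m$.

Let $W$ be a log resolution of one of the pairs, on which the nef part descends, with snc divisor $\sum E_a$. For a vector $\nu$ of nonnegative integers with support $I$, put $a_\nu=\sum\nu_aa_{E_a}$. Let $E_I^\circ$ be the set of points lying on exactly the divisors indexed by $I$, and let $P(E^\circ_I;z)$ be its virtual Poincar\'e polynomial. Define
\[
e(X,B+M)=\sum_\nu P(E_I^\circ;z)\,(z^2-1)^{|I|}\,z^{-2\varphi(a_\nu)}\in\zz((z^{-1/m})).
\]
This is the realization of the motivic integral of $\mathbb L^{-\varphi(-\ord B_W)}$, where $B_W$ is the crepant boundary. Since $\varphi(a+1)=\varphi(a)+1$, the change of variables formula~\cite{DL99} shows that it does not depend on $W$. Let $\bar e$ be the sum of the terms of $e$ with exponent greater than $-2$. We order such sums lexicographically, starting from the highest exponent.

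We claim that every flip strictly decreases $\bar e$. Compute on a common log resolution of the two sides. For $E_I^\circ\neq\emptyset$, the polynomial $P(E_I^\circ;z)(z^2-1)^{|I|}$ has degree $2n$ and positive leading coefficient. Also $a_\nu\le a_\nu^+$ for all $\nu$. So it suffices to find $\nu$ with $E_I^\circ\ne\emptyset$, $\varphi(a_\nu)<\varphi(a_\nu^+)$ and $a_\nu<n+1$.

Theorem~\ref{crossing} with $\theta=0$ gives $v$ with $\varphi(a_v)<\varphi(a_v^+)$ and $a_v<n+1$. Put $\nu_a=v(E_a)$. Then
\[
a_v-a_\nu=a_v^+-a_\nu^+=a_v\Bigl(W,\sum E_a\Bigr)\in\zz_{\ge0},
\]
so $\nu$ has the required properties. This proves the claim. In particular, the sums $\bar e(X_i,B_i+M_i)$ are pairwise distinct.

Finally, fix a number $b$. All log discrepancies of prime divisors in the sequence are bounded below by a positive constant, determined by the first pair. Suppose that $b(X_i,B_i+M_i)\le b$, and compute on a resolution attaining the minimum. Then only boundedly many $\nu$ contribute to $\bar e$, and the polynomials $P(E_I^\circ;z)$ have bounded coefficients. So $\bar e$ belongs to a finite set depending only on $b$ and the first pair. Hence $b(X_i,B_i+M_i)\le b$ for only finitely many $i$.
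\end{proof}

\end{document}
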